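# Random Shuffling Beats the 1-Norm in Hamiltonian Simulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A persistent bottleneck in quantum simulation is that the cost of a Pauli sum $H=\sum_{j=1}^L c_jP_j$ is set by its 1-norm $\lambda=\sum_j|c_j|$, which can be $\sqrt L$ times its spectral norm. We remove this loss. Given any bound $\Lambda\ge\|H\|$, we simulate $H$ for time $t\ge1/\Lambda$ with $\tilde O(L\Lambda t)$ Pauli rotations, and we block-encode $H/(2\Lambda)$ with $\tilde O(L)$ of them. The dependence on precision is polylogarithmic. At such precision, the best earlier worst-case bounds known to us are $\tilde O(L^{3/2}\Lambda t)$ and $\tilde O(L^{3/2})$. The algorithm shuffles the terms once. Its analysis extends to all orders a second-order cancellation that HaoChen and Sra used to study SGD without replacement. The bounds hold for arbitrary Hermitian terms with $\|\sum_jH_j^2\|\le\Lambda^2$, and in that setting we prove a matching lower bound for oblivious algorithms. For Pauli sums we also derandomize the order. Further consequences concern linear combinations of arbitrary unitaries and the synthesis of sparse unitaries.

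## 1 Introduction

We study the quantum simulation of a finite sum of Hermitian matrices,

$$H=\sum_{j=1}^L H_j, \tag{1.1}$$

in which each term is easy to exponentiate. The standard example is a *Pauli sum*: $H_j=c_jP_j$, with real $c_j$ and distinct Pauli strings $P_j$. The task is to implement $e^{-itH}$ to error $\epsilon$.

The leading general methods [4, 20] treat (1.1) as a linear combination of unitaries (LCU) [10]. They spend about $L$ gates to place $H/\lambda$ in a block of a unitary, where $\lambda=\sum_j\|H_j\|$. They then call that unitary about $\lambda t$ times.

The dynamics, however, runs on the time scale $1/\|H\|$. For a Pauli sum, $\|H\|\le\lambda\le\sqrt L\,\|H\|$, and both extremes occur. These methods therefore pay for every cancellation among the terms, up to a factor $\sqrt L$. Phase estimation, linear system solvers and other algorithms built on the same block-encoding pay the same factor. Much work has gone into reducing $\lambda$ for particular Hamiltonians, which raises a general question:

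> *Can every Pauli sum be simulated to high precision at cost about $L\|H\|t$, instead of $L\lambda t$?*

We prove that it can. The idea comes from optimization. HaoChen and Sra [13] view one shuffled epoch of SGD as a full gradient step plus an ordering error. To leading order, the mean of this error is a sum of $\nabla^2f_i\,\nabla f_j$ over pairs $i\ne j$. They write it as a product of two full sums minus the diagonal $i=j$. At the optimum the full gradient vanishes, so only the small diagonal remains.

A pass of a product formula through (1.1) is also an epoch, and the corresponding identity is

$$\sum_{i\ne j}H_iH_j=H^2-\sum_jH_j^2. \tag{1.2}$$

The right side does not involve $\lambda$. We show that this persists at every order, and for the second moment of the error as well as its mean.

**Table 1.** Simulation cost for $\Lambda t\ge1$. Logarithms and the cost of a single term are omitted.

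| Method | Cost | Cost when $\lambda=\sqrt L\Lambda$ |
|---|---|---|
| Taylor series, qubitization [4, 20] | $L\lambda t$ | $L^{3/2}\Lambda t$ |
| High-order product formulas [3, 8] | $L\lambda t\,(\lambda t/\epsilon)^{o(1)}$ | $L^{3/2}\Lambda t\,(L\Lambda t/\epsilon)^{o(1)}$ |
| qDRIFT [5] | $(\lambda t)^2/\epsilon$ | $L(\Lambda t)^2/\epsilon$ |
| **Corollary 1** (order $p$, no ancillas) | $L\Lambda t\,(\Lambda t/\epsilon)^{1/p}$ | same |
| **Theorems 2 and 4** | $L\Lambda t$ | same |

### 1.1 Summary of results

We count rotations generated by single terms. The parameter $\Lambda$ is a known bound on both $\|H\|$ and $\|\sum_jH_j^2\|^{1/2}$. For Pauli sums the second bound follows from the first.

- After one random shuffle, the $k$-th Taylor coefficient of a pass has root-mean-square size at most $(3\Lambda)^k$, whatever the dimension and the number of terms (Theorem 1). Suzuki formulas therefore run on the time scale $1/\Lambda$.
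- We simulate $H$ with $\tilde O(L(1+\Lambda t))$ rotations and block-encode $H/(2\Lambda)$ with $\tilde O(L)$ rotations (Theorem 2).
- Every oblivious algorithm for general terms needs $\Omega(L\Lambda t)$ rotations (Theorem 3).
- For Pauli sums, an order computable in polynomial time gives the same results in operator norm, with extra logarithmic factors in $L$ (Theorem 4).
- Linear combinations of arbitrary unitaries can be encoded without paying the 1-norm (Theorem 5). Every $n$-qubit unitary with $L$ nonzero entries has an approximating circuit of size $\tilde O(n^2L)$ (Theorem 6).

### 1.2 Related work

Low and Chuang [19] proposed reducing the normalization of a block-encoding as a route to faster simulation. Their amplification procedure turns $H/\lambda$ into $H/(2\Lambda)$, but it calls the original circuit about $\lambda/\Lambda$ times. Loaiza et al. [17] show that half the spectral range is the least possible LCU 1-norm, and describe the optimal decomposition as practically unattainable in general. Cortes et al. [11] study how far the decompositions used in chemistry are from such limits. In the different model of sparse-matrix queries, spectral-norm bounds are known [15, 18], and they carry a necessary factor $\sqrt d$ for sparsity $d$. Zlokapa, Allen and Harrow [24] prove tight lower bounds when only the norms of the individual terms are prescribed. Our algorithms use one further number, $\Lambda$.

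The closest work is by Childs, Ostrander and Su [8], who analyze randomly permuted Suzuki formulas. They show that words with no repeated term cancel from the mean error. They bound the other words, and the fluctuations, by the triangle inequality, so their number of steps still exceeds $\lambda t$. Commutator bounds [9] and ordering-aware bounds [16] improve on the 1-norm when many terms commute. Chen and Brandão [6] obtain 2-norm scaling for local Hamiltonians when the input state or the coefficients are random. Our results need no locality and allow arbitrary coefficients and inputs.

Several of our tools are borrowed. Lemma 1, and its combination with inclusion–exclusion, follow Pisier [21]. Albar, Junge and Zhao [1] applied that method to matrix products sampled without replacement. Our fixed-input error measure appears in [6, 7]. Recovering $H$ from finite differences of product formulas was used by Seki and Yunoki [22]. Hashing Pauli strings by commutation relations is familiar from noise estimation [14], and our dyadic argument is of Rademacher–Menshov type. The lower bound uses the weighted path of [3] and the hybrid method of [2].

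## 2 Background and problem setup

All spaces are finite dimensional, $L\ge2$, $0<\epsilon\le1/2$, and $\|\cdot\|$ is the spectral norm. We are given $\Lambda>0$ such that

$$\|H\|\le\Lambda,\qquad \Big\|\sum_jH_j^2\Big\|\le\Lambda^2. \tag{2.1}$$

For a Pauli sum on $n$ qubits, $\sum_jH_j^2=2^{-n}\operatorname{tr}(H^2)\,I$. In that case (2.1) says only that $\|H\|\le\Lambda$.

A *rotation* is a gate $\exp(-i\theta Z\otimes H_j)$, where $\theta$ is real and $Z$ acts on an ancilla qubit. Setting the ancilla to $|0\rangle$ gives $e^{-i\theta H_j}$. Adding a control costs two rotations and two CNOT gates. All other gates are arbitrary one- and two-qubit gates. A rotation for a Pauli string of weight at most $\kappa$ costs $O(\kappa)$ such gates.

For a random matrix $X$, define

$$\|X\|_{\rm rms}=\|\mathbb E\,X^\dagger X\|^{1/2}=\sup_{\|\psi\|=1}\big(\mathbb E\|X\psi\|^2\big)^{1/2}.$$

This is a norm. It equals $\|X\|$ for deterministic $X$ and is unchanged by tensoring with an identity. Moreover,

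$$\|CXV\|_{\rm rms}\le\|X\|_{\rm rms} \tag{2.2}$$

whenever $C$ and $V$ are contractions and $V$ is deterministic. The matrix $C$ may depend on $X$.

The *block* of a circuit $C$ is $(\langle0|\otimes I)C(|0\rangle\otimes I)$, where $|0\rangle$ is the initial state of the ancillas. We say that $C$ *block-encodes* $M$ to error $\epsilon$ if its block is within $\epsilon$ of $M$ in the rms norm. It *simulates* $H$ to error $\epsilon$ if

$$\big\|C(|0\rangle\otimes I)-|0\rangle\otimes e^{-itH}\big\|_{\rm rms}\le\epsilon.$$

By convexity, the averaged channel is then within $2\epsilon$ of the ideal evolution in diamond norm.

### 2.1 The algorithms under study: shuffled passes

Draw a uniformly random permutation $\sigma$ of $[L]=\{1,\dots,L\}$ once, and keep it for the whole computation. The *forward pass* is

$$U(z)=e^{zH_{\sigma(1)}}\cdots e^{zH_{\sigma(L)}}=\sum_{k\ge0}z^kU_k,$$

and the *backward pass* is $U(\bar z)^\dagger$. Both are unitary for imaginary $z$. Since each term is visited exactly once, $U_1=H$ for every $\sigma$.

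A *product formula* $S(z)=\sum_kz^kS_k$ is a product of forward and backward passes evaluated at $a_1z,\dots,a_sz$, for fixed real $a_u$. Its *weight* is $A=\sum_u|a_u|>0$. It has *order* $p\ge1$ if $S_k=H^k/k!$ for all $k\le p$ and all choices of terms, which forces $A\ge1$. For even $p$, Suzuki's formula [23] has order $p$, with $A\le s=2\cdot5^{p/2-1}$.

## 3 Error analysis of shuffled passes

We first bound the Taylor coefficients of shuffled product formulas. We then use those bounds to reach high precision, and finally show that the resulting cost is necessary.

### 3.1 Shuffling for product formulas

**Theorem 1.** *Assume (2.1). For every product formula of weight $A$ and every $k\ge1$,*

$$\|S_k\|_{\rm rms}\le(3A\Lambda)^k.$$

Section 5 outlines the argument, and Appendix A gives the proof. Summing the Taylor series gives an algorithm with no ancillas.

**Corollary 1.** *If $S$ has order $p$ and the positive integer $r$ is at least $6A\Lambda t$, then*

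$$\big\|S(-it/r)^r-e^{-itH}\big\|_{\rm rms}\le\frac{4(3A\Lambda t)^{p+1}}{r^p}.$$

*Hence, for $\Lambda t\ge1$, a shuffled Suzuki formula simulates $H$ to error $\epsilon$ with $O_p\big(L\Lambda t\,(\Lambda t/\epsilon)^{1/p}\big)$ exponentials of single terms.*

### 3.2 Shuffling for high precision

Theorem 1 says that $U(z)$ behaves like a bounded analytic function on a disk of radius about $1/\Lambda$. Its derivative at zero is exactly $H$. A finite-difference formula therefore recovers $H$ from a few passes, with exponentially small error. We apply the LCU construction to these passes.

**Theorem 2.** *Assume (2.1). After one random shuffle:*

*(a) Let $\mu=\log_2((2+\Lambda t)/\epsilon)$. We can simulate $H$ for time $t\ge0$ to error $\epsilon$ with*

$$O\big(L(1+\Lambda t)\,\mu\log\mu\big)$$

*rotations, $O(L(1+\Lambda t)\mu^2)$ other gates and $O(\log\mu)$ ancillas.*

*(b) Let $\mu=\log_2(2/\epsilon)$. We can block-encode $H/(2\Lambda)$ to error $\epsilon$ with $O(\mu^2\log\mu)$ rotations per term, $O(L\mu^3)$ other gates and $O(\log\mu)$ ancillas.*

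The constants are absolute, and the proof is in Appendix B. A block of a unitary has norm at most one, so for $\Lambda=\|H\|$ the normalization in (b) is within a factor two of the best possible.

### 3.3 Understanding the dependence on $L$

One might hope to replace the product $L\Lambda t$ by a sum. Call an algorithm *oblivious* if it accesses the terms only through rotations, and draws its circuit from a distribution depending only on $L,\Lambda,t,\epsilon$ and the dimension. The algorithms above are oblivious.

**Theorem 3.** *Let $\Lambda t\ge2$. In sufficiently large dimension, an oblivious algorithm that simulates every instance of (2.1) to error $1/2$ uses, in the worst case, more than*

$$\frac{L-1}{11}\left\lfloor\frac{2\Lambda t}{\pi}\right\rfloor$$

*rotations.*

Theorem 2(a) is thus optimal in its model up to logarithmic factors. The choice of order matters too, because Theorem 1 fails for arbitrary orders.

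**Proposition 1.** *For arbitrarily large $L$, there is a Pauli sum with $\lambda=\sqrt L\,\|H\|$ and an order of its terms for which $\|U_2\|\ge\lambda^2/8$.*

Both statements are proved in Appendix C.

## 4 Pauli sums

For Pauli sums, a hash can replace the shuffle. We label each term by its commutation pattern with a few test strings and sort by label. The terms sharing a label prefix form a group. An averaging identity bounds the sum of the squares of these groups by $\|H\|^2$, for every prefix length.

**Theorem 4.** *Let $H$ be a sum of $L$ distinct Pauli terms of weight at most $\kappa$, and let $\Lambda\ge\|H\|$. A deterministic polynomial-time algorithm finds an order in which every product formula of weight $A$ satisfies*

$$\|S_k\|\le(10A\Lambda\log_2L)^k\qquad(k\ge1).$$

*Consequently there are deterministic circuits, with error $\epsilon$ in operator norm, that*

*(a) simulate $H$ for time $t$ with $\kappa L(1+\Lambda t)\operatorname{polylog}\big(L(1+\Lambda t)/\epsilon\big)$ gates;*

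*(b) block-encode $H/(2\Lambda)$ with $\kappa L\operatorname{polylog}(L/\epsilon)$ gates.*

The order depends only on the strings, not on their coefficients. The proof is in Appendix D.

The size in (b) is nearly optimal in $L$. Take $H=L^{-1}\sum_jZ_j$ and $\Lambda=1$. If a circuit never touches qubit $j$, its block commutes with $X_j$, so its error is at least $1/(2L)$. Any smaller error requires at least $L/2$ gates.

## 5 Proof sketch of Theorem 1

We expand $S_k^\dagger S_k$ into words $H_{\sigma(q_1)}\cdots H_{\sigma(q_{2k})}$, and average each word over $\sigma$ before taking its norm. The average is a sum over distinct indices. As in (1.2), we rewrite it using sums in which indices are allowed to coincide. These sums have a uniform bound.

**Lemma 1.** *For a partition $\pi$ of $[K]$, let $\Sigma_\pi=\sum H_{j_1}\cdots H_{j_K}$, where the sum is over all $j\in[L]^K$ that are constant on each block of $\pi$. Under (2.1), $\|\Sigma_\pi\|\le\Lambda^K$.*

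A sum over $\ell$ distinct indices is a signed combination of $\ell!$ such sums. This gives the higher-order counterpart of the pair estimate in [13, Lemma 2].

**Lemma 2.** *Assume (2.1). If $q\in[L]^K$ has exactly $\ell$ distinct entries, then*

$$\big\|\mathbb E\,H_{\sigma(q_1)}\cdots H_{\sigma(q_K)}\big\|\le\Lambda^K\Big/\binom L\ell.$$

There are $\binom L\ell$ choices for the set of entries of $q$, so $L$ cancels when we sum over words. What remains is a count of the ordered partitions of $[2k]$. The factorials in the exponential series offset this count, up to a factor $9^k$.

## 6 Discussion of results

**Comparison with qubitization.** The choice $\Lambda=\lambda$ always satisfies (2.1). So our bound never exceeds the generic qubitization bound by more than logarithmic factors, and it gains a factor $\lambda/\Lambda$. For Pauli sums this gain can be $\sqrt L$. Structured Hamiltonians may have LCU circuits much smaller than $L$, and we claim no improvement over those.

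**Comparison with independent sampling.** qDRIFT samples terms with replacement, as SGD does. Its linear Taylor coefficient equals $H$ only on average, so a finite difference of its sampled circuits would retain the sampling noise. A shuffled pass has no noise in that coefficient.

**Comparison with commutator bounds.** Our analysis ignores locality, so commutator bounds are better for lattice models. Dense interactions can reverse the comparison. Consider a 4-local Hamiltonian with $\Theta(n^4)$ coefficients of unit size and norm $O(n^{5/2})$. Up to subpolynomial factors, generic qubitization gives $n^8t$, the local bound of [9] gives $n^7t$, and Theorem 4 gives $n^{13/2}t$. For independent Gaussian coefficients, the specialized bound of [6] is smaller still.

**Knowledge of $\Lambda$.** A valid bound must be supplied, since computing $\|H\|$ is hard in general. Any certificate will do, and it need not come with a decomposition of $H$.

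**Dependence on the input.** Theorems 1 and 2 cover every input chosen independently of $\sigma$, including inputs entangled with a reference system. Theorem 4 covers all inputs with a single circuit.

## 7 Extensions

Both extensions apply our results to the Hermitian dilation $|0\rangle\langle1|\otimes M+|1\rangle\langle0|\otimes M^\dagger$ of a matrix $M$. They are proved in Appendix E.

### 7.1 Shuffling for linear combinations of unitaries

**Theorem 5.** *Let $M=\sum_{j=1}^Lc_jV_j$, with $c_j>0$ and $V_j$ unitary. Suppose that $\Lambda\ge\max\{\|M\|,(\sum_jc_j^2)^{1/2}\}$. A randomized circuit block-encodes $M/(2\Lambda)$ to error $\epsilon$ using each controlled $V_j$ and its inverse $\operatorname{polylog}(1/\epsilon)$ times.*

Amplifying the usual LCU circuit to this normalization uses each $V_j$ about $\sum_jc_j/\Lambda$ times.

### 7.2 Sparse matrices

Suppose a $d$-sparse unitary is given as a list of its $L$ nonzero entries. Implementing the oracles of [15, 18] by table lookup leads to about $L\sqrt d$ gates. Visiting the entries in row-major order removes the factor $\sqrt d$.

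**Theorem 6.** *Let $M$ be a $2^n\times2^n$ matrix with $L$ listed nonzero entries, and let $\Lambda\ge\|M\|$. A deterministic circuit with $n^2L\operatorname{polylog}(n/\epsilon)$ gates block-encodes $M/(2\Lambda)$ to error $\epsilon$. If $M$ is unitary, a circuit of this size implements $M$ itself to error $\epsilon$, using ancillas.*

## 8 Conclusion and open problems

Up to logarithmic factors, every Pauli sum can be block-encoded at a given spectral-norm bound with one pass through its terms. It can be simulated with $1+\Lambda t$ passes, again up to logarithms. Both facts follow from one cancellation: a shuffled pass depends on the terms through their sum and their squares.

Three questions remain open. Can the precision enter additively, with cost $O(L(\Lambda t+\log(1/\epsilon)))$? For local Hamiltonians, can $\Lambda$ be replaced by the spectral norm of the terms meeting one site? Finally, Theorem 3 concerns black-box terms, and we do not prove an $\Omega(L\Lambda t)$ gate lower bound for explicit time-independent Pauli sums.

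## A Proof of Theorem 1

**Proof of Lemma 1.** Give each block of $\pi$ of size at least two its own auxiliary register, with basis $|0\rangle,\dots,|L\rangle$. For each position $i\in[K]$, define an operator $X_i$ on the system and the register of the block containing $i$:

$$X_i=\begin{cases}H&\text{if }\{i\}\text{ is a block},\\ \sum_j|0\rangle\langle j|\otimes H_j&\text{if }i\text{ is first in a larger block},\\ \sum_j|j\rangle\langle0|\otimes H_j&\text{if }i\text{ is last in a larger block},\\ \sum_j|j\rangle\langle j|\otimes H_j&\text{otherwise}.\end{cases}$$

The first operator has norm $\|H\|$. The next two have norm $\|\sum_jH_j^2\|^{1/2}$. The last has norm $\max_j\|H_j\|$, which is at most $\|\sum_jH_j^2\|^{1/2}$. Hence $\|X_i\|\le\Lambda$.

Take the block of $X_1\cdots X_K$ in which all registers start and end in $|0\rangle$. Each register forces the indices in its block of $\pi$ to agree, and no other constraint arises. The result is $\Sigma_\pi$, so $\|\Sigma_\pi\|\le\Lambda^K$. ∎

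**Proof of Lemma 2.** Number the distinct entries of $q$ by $1,\dots,\ell$, and let $\beta(i)$ be the number assigned to $q_i$. The expectation equals

$$\frac{(L-\ell)!}{L!}\sum_{j\in[L]^\ell}\mathbf 1[j_1,\dots,j_\ell\text{ distinct}]\;H_{j_{\beta(1)}}\cdots H_{j_{\beta(K)}}.$$

The matrix $(\mathbf 1[j_a=j_b])_{a,b\le\ell}$ is the identity when the indices are distinct, and otherwise has two equal rows. Expanding its determinant gives

$$\mathbf 1[j_1,\dots,j_\ell\text{ distinct}]=\sum_{g\in\mathrm{Sym}(\ell)}\operatorname{sgn}(g)\prod_{a=1}^\ell\mathbf 1[j_a=j_{g(a)}].$$

For fixed $g$, the resulting sum over $j$ is $\pm\Sigma_\pi$. Here $\pi$ groups the positions whose $\beta$-values lie in the same cycle of $g$. By Lemma 1, the expectation has norm at most $\frac{(L-\ell)!}{L!}\,\ell!\,\Lambda^K$. ∎

**Proof of Theorem 1.** Expanding all the exponentials gives

$$S_k=\sum_{q\in[L]^k}c(q)\,H_{\sigma(q_1)}\cdots H_{\sigma(q_k)},$$

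with real coefficients $c(q)$ that do not depend on $\sigma$.

Let $x_1,\dots,x_L$ be commuting variables. In the same expansion, replace $a_u$ by $|a_u|$ and $H_{\sigma(i)}$ by $x_i$. The formula becomes $\exp(zA\sum_ix_i)$. By the triangle inequality,

$$\sum_{q\in[L]^k}|c(q)|\,x_{q_1}\cdots x_{q_k}\ \le\ \frac{A^k}{k!}(x_1+\dots+x_L)^k \tag{A.1}$$

coefficient by coefficient. All coefficients are nonnegative, so this comparison survives squaring.

Now expand $S_k^\dagger S_k$ and apply Lemma 2 to each word. The bound for a word depends only on the number of distinct variables in its monomial. Write $\ell(q)$ for the number of distinct entries of $q$. The square of (A.1) gives

$$\|\mathbb E\,S_k^\dagger S_k\|\le\frac{(A\Lambda)^{2k}}{(k!)^2}\sum_{q\in[L]^{2k}}\binom L{\ell(q)}^{-1}. \tag{A.2}$$

The number of $q$ with $\ell(q)=\ell$ is $\binom L\ell$ times the number of surjections $[2k]\to[\ell]$. So the sum in (A.2) is at most $F_{2k}$, where $F_K$ counts the ordered partitions of $[K]$.

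Choosing the first block of an ordered partition shows that $f_K=F_K/K!$ satisfies

$$f_0=1,\qquad f_K=\sum_{i=1}^K\frac{f_{K-i}}{i!}.$$

Since $\sum_{i\ge1}(\ln2)^i/i!=1$, induction gives $f_K\le(\ln2)^{-K}$. Therefore

$$\|S_k\|_{\rm rms}^2\le\binom{2k}k\Big(\frac{A\Lambda}{\ln2}\Big)^{2k}\le\Big(\frac{2A\Lambda}{\ln2}\Big)^{2k}\le(3A\Lambda)^{2k}.\qquad∎$$

**Proof of Corollary 1.** Put $S=S(-it/r)$, $V=e^{-itH/r}$ and $x=3A\Lambda t/r\le1/2$. The two Taylor series agree through degree $p$, so

$$\|S-V\|_{\rm rms}\le\sum_{k>p}2x^k\le4x^{p+1}.$$

Next write $S^r-V^r=\sum_{i=0}^{r-1}S^{r-1-i}(S-V)V^i$. The right factor of each summand is deterministic and the left factor is unitary. Thus (2.2) applies even though all steps use the same permutation, and the total is at most $4rx^{p+1}$. Each step uses $sL$ exponentials, which gives the stated cost. ∎

## B Proof of Theorem 2

We prove a slightly more general statement, for reuse in Appendices D and E. Say that an order, random or fixed, has *scale* $R\ge3\Lambda$ if

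$$\|U_k\|_{\rm rms}\le R^k\quad\text{and}\quad\|U_k^\dagger\|_{\rm rms}\le R^k\qquad(k\ge1).$$

Theorem 1, applied to the forward and backward passes, shows that a random order has scale $3\Lambda$.

We use two published results. In both, $C$ is a circuit with $a\ge1$ ancillas whose block $G$ is Hermitian, and $0<\eta<1/2$. A circuit *of degree $d$* makes $O(d)$ calls to $C$, $C^\dagger$ or their controlled versions. It uses $O(ad)$ further gates and $O(a)$ ancillas.

**Fact 1** ([20]; [12, Theorem 58 and Corollary 60]). For $\tau\ge0$, there is a circuit of degree $O(\tau+\log(1/\eta))$ whose block is within $\eta$ of $e^{-i\tau G}$.

**Fact 2** ([19]; [12, Corollary 18 and the proof of Theorem 30]). For $\gamma>1$, there is a real odd polynomial $P$ of degree $d=O(\gamma\log(\gamma/\eta))$ such that $|P|\le1$ on $[-1,1]$ and $|P(x)-\gamma x|\le\eta$ for $|x|\le1/(2\gamma)$. There is a circuit of degree $d$ whose block is $P(G)$.

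**Lemma 3.** *Suppose the order has scale $R$, and let $m\ge2$ be a power of two. There are an explicit number $\alpha\in[2R,10mR]$ and a circuit whose block $G$ is Hermitian and satisfies*

$$\|G-H/\alpha\|_{\rm rms}\le2\cdot4^{-m}.$$

*The circuit uses $O(\log m)$ rotations per term, $O(L\log m+m)$ other gates and $\log_2(4m)$ ancillas.*

*Proof.* **Finite differences.** Let $Y=\{\pm1,\pm3,\dots,\pm(2m-1)\}$ and $\omega(x)=\prod_{y\in Y}(x-y)$. Let $w_y$ be the derivative at zero of the Lagrange polynomial $\omega(x)/((x-y)\omega'(y))$. Interpolation is exact below degree $2m$, so

$$\sum_yw_yy^k=\mathbf 1[k=1]\qquad(0\le k<2m). \tag{B.1}$$

Since $\omega$ is even, $w_y=-\omega(0)/(y^2\omega'(y))$. At the $i$-th node, counted from zero,

$$|\omega'(y)|=2^{2m-1}\,i!\,(2m-1-i)!\ge2^{2m-1}m!\,(m-1)!.$$

On the other hand,

$$|\omega(0)|=(2m-1)\prod_{i=1}^{m-1}(4i^2-1)\le2^{2m-1}m!\,(m-1)!.$$

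Thus $|w_y|\le y^{-2}$, and $W=\sum_y|w_y|$ is at most $\pi^2/4$. The case $k=1$ of (B.1) gives $W\ge1/(2m)$.

**Error.** Set $\delta=1/(4mR)$ and $\alpha=W/\delta\in[2R,10mR]$. Define

$$B=\frac iW\sum_yw_y\,U(-i\delta y),\qquad G=\frac{B+B^\dagger}2.$$

By (B.1),

$$B-\frac H\alpha=\frac iW\sum_{k\ge2m}\sum_yw_y(-i\delta y)^kU_k.$$

Since $\delta|y|R\le1/2$, this matrix and its adjoint both have rms norm at most $\sum_{k\ge2m}2^{-k}=2\cdot4^{-m}$. The same bound follows for $G-H/\alpha$.

**Circuit.** The matrix $G$ is a combination of the $4m$ unitaries $U(-i\delta y)$ and $U(-i\delta y)^\dagger$, with coefficients of total modulus one. The LCU circuit prepares the square roots of the moduli, applies the selected unitary, and undoes a second preparation that accounts for the phases. Its block is exactly $G$. The two preparations act on $\log_2(4m)$ qubits and cost $O(m)$ gates.

To implement the selection, store $y$ as an eigenvalue of

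$$\hat y=\sum_{l=0}^{\log_2m}2^lZ_l,$$

whose spectrum is exactly $Y$. One more qubit, with Pauli operator $Z'$, chooses between the pass and its inverse. The selection is then a product of $2L$ factors of the form

$$\exp\Big(\mp i\delta\,\hat y\otimes\tfrac{I\pm Z'}2\otimes H_j\Big).$$

Each factor splits into $2\log_2(2m)$ commuting gates, generated by $Z_l\otimes H_j$ or $Z_lZ'\otimes H_j$. Each such gate is one rotation and at most two CNOT gates. ∎

**Part (a).** Let $m$ be the least power of two with $2^m\ge80(1+Rt)/\epsilon^2$, and put $G_0=H/\alpha$. Duhamel's formula reads

$$e^{-i\alpha tG}-e^{-itH}=-i\int_0^{\alpha t}e^{-i(\alpha t-s)G}(G-G_0)e^{-isG_0}\,ds.$$

By (2.2) and Lemma 3, its rms norm is at most $20mRt\,4^{-m}\le\epsilon^2/4$.

Apply Fact 1 with $\tau=\alpha t$ and $\eta=\epsilon^2/4$. The resulting circuit $C'$ has a block $B'$ with $\|B'-e^{-itH}\|_{\rm rms}\le\epsilon^2/2$. For every unit vector $\psi$,

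$$\mathbb E\big\|C'(|0\rangle\otimes\psi)-|0\rangle\otimes e^{-itH}\psi\big\|^2=2-2\operatorname{Re}\mathbb E\langle e^{-itH}\psi,B'\psi\rangle\le\epsilon^2.$$

The circuit has degree

$$O\big((1+Rt)m\big),\qquad m=O\big(\log((2+Rt)/\epsilon)\big). \tag{B.2}$$

Take $R=3\Lambda$ and multiply by the costs in Lemma 3.

**Part (b).** Put $\rho=R/\Lambda$ and again $G_0=H/\alpha$, with $m$ to be chosen. Apply Fact 2 with $\gamma=\alpha/(2\Lambda)\in[3,5m\rho]$ and $\eta=\epsilon/2$. Since $\|G_0\|\le1/(2\gamma)$,

$$\|P(G_0)-H/(2\Lambda)\|\le\epsilon/2.$$

It remains to compare $P(G)$ with $P(G_0)$. Let $\mathsf T_k$ and $\mathsf U_k$ be the Chebyshev polynomials of the first and second kinds. Put $\Delta=G-G_0$ and $E_k=\mathsf T_k(G)-\mathsf T_k(G_0)$. Then $E_0=0$, $E_1=\Delta$, and

$$E_{k+1}=2GE_k-E_{k-1}+2\Delta\,\mathsf T_k(G_0).$$

Solving this recurrence gives

$$E_k=\mathsf U_{k-1}(G)\Delta+2\sum_{i=1}^{k-1}\mathsf U_{k-1-i}(G)\,\Delta\,\mathsf T_i(G_0).$$

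Both $G$ and $G_0$ are Hermitian contractions. On $[-1,1]$ we have $|\mathsf U_l|\le l+1$ and $|\mathsf T_l|\le1$, so (2.2) yields $\|E_k\|_{\rm rms}\le k^2\|\Delta\|_{\rm rms}$. The Chebyshev coefficients of $P$ have modulus at most two. Hence

$$\|P(G)-P(G_0)\|_{\rm rms}\le2d^3\|\Delta\|_{\rm rms}\le4d^3\,4^{-m}.$$

Here $d=O(m\rho\log(m\rho/\epsilon))$. So the right side is at most $\epsilon/2$ for a suitable power of two $m$, with

$$m=\Theta(\log(\rho/\epsilon)),\qquad d=O(\rho m^2). \tag{B.3}$$

Take $\rho=3$ and multiply by the costs in Lemma 3. ∎

## C Proofs of Theorem 3 and Proposition 1

**Proof of Theorem 3.** Let $T=\lfloor2\Lambda t/\pi\rfloor\ge1$. Suppose the algorithm always uses at most $Q\le T(L-1)/11$ rotations. By padding with zero-angle rotations, assume it uses exactly $Q$.

**The instances.** Fix $x_0=1$, and draw $x_1,\dots,x_T$ independently and uniformly from $[N]$. Put $\phi_k=|k,x_k\rangle\in\mathbb C^{T+1}\otimes\mathbb C^N$. For $1\le k\le T$, define the edge operator

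$$J_k=\frac\pi{2t}\sqrt{k(T+1-k)}\,\big(\phi_k\phi_{k-1}^\dagger+\phi_{k-1}\phi_k^\dagger\big).$$

Independently, draw $o\in[L]^T$ uniformly among the sequences with no two consecutive entries equal. Set $H_j=\sum_{k:\,o_k=j}J_k$.

On the span of the $\phi_k$, the sum $H$ is the restriction of $\frac\pi{2t}(X_1+\dots+X_T)$ to the symmetric subspace of $T$ qubits. It vanishes on the orthogonal complement. Therefore

$$\|H\|=\frac{\pi T}{2t}\le\Lambda,\qquad e^{-itH}\phi_0=(-i)^T\phi_T.$$

The edges of any one term are vertex-disjoint. So $\sum_jH_j^2=\sum_kJ_k^2$, which is the diagonal part of $H^2$, and (2.1) holds. On input $\phi_0$, an algorithm with error $1/2$ must leave the system in $\phi_T$ with probability at least $3/4$.

**Progress along the path.** Fix the algorithm's circuit, and let $j_1,\dots,j_Q$ be the indices of its rotations. Set $k_0=0$. Set $k_q=k_{q-1}+1$ if $k_{q-1}<T$ and $j_q=o_{k_{q-1}+1}$, and $k_q=k_{q-1}$ otherwise.

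If $k_Q=T$, then $o$ is a subsequence of $(j_1,\dots,j_Q)$. There are at least $(L-1)^T$ possible sequences $o$, so

$$\Pr[k_Q=T]\le\binom QT(L-1)^{-T}\le\Big(\frac{eQ}{T(L-1)}\Big)^T\le\frac14.$$

**The hybrid.** Now also fix $o$. Define a hybrid circuit by deleting all edges $k>k_q$ from the $q$-th rotation. Its state just before that rotation depends only on $x_0,\dots,x_{k_{q-1}}$.

A deleted edge $k$ satisfies $k\ge k_{q-1}+2$. Indeed, $k=k_{q-1}+1$ and $o_k=j_q$ would force $k_q=k$. Since the edges of a term are disjoint, the true and hybrid rotations agree on the orthogonal complement of $\operatorname{span}\{\phi_k:k>k_{q-1}\}$.

By independence, the hybrid state has expected squared norm at most $1/N$ in that span. Telescoping over the rotations shows that the expected distance between the two final states is at most $2Q/\sqrt N$.

If $k_Q<T$, the final hybrid state is independent of $x_T$. Its component on $\phi_T$ then has expected norm at most $1/\sqrt N$. The success probability is at most the norm of the corresponding component of the true state. Averaged over instances and circuits, it is therefore at most

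$$\frac14+\frac{2Q+1}{\sqrt N}.$$

For large $N$ this is below $3/4$, a contradiction. ∎

**Proof of Proposition 1.** Let $n$ be even and $N=2^n$. Let $F$ be the tensor product of $n/2$ controlled-$Z$ gates, each equal to $(I+Z_1+Z_2-Z_1Z_2)/2$ on its two qubits. Then $F$ has $N$ diagonal Pauli terms, with coefficients $\pm N^{-1/2}$.

Take $H=(X+Y)\otimes F$. It has $L=2N$ terms, with $\|H\|=\sqrt2$ and $\lambda=2\sqrt N=\sqrt L\,\|H\|$.

Split $F=F_++F_-$ by the sign of the coefficients. On $|0^n\rangle$, these two parts have eigenvalues $f_\pm=(1\pm\sqrt N)/2$. List the terms in four consecutive groups:

$$X\otimes F_+,\quad Y\otimes F_+,\quad X\otimes F_-,\quad Y\otimes F_-.$$

On the invariant subspace $\mathbb C^2\otimes|0^n\rangle$,

$$U_2-U_2^\dagger=\sum_{a<b}[H_{\sigma(a)},H_{\sigma(b)}]=(f_+^2+f_-^2)[X,Y]=i(N+1)Z.$$

Thus $\|U_2\|\ge N/2=\lambda^2/8$. ∎

## D Proof of Theorem 4

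Suppose the terms carry distinct labels in $\{0,1\}^b$, with $b\ge1$. For a binary word $u$ of length at most $b$, let $H_{[u]}$ be the sum of the terms whose labels begin with $u$.

**Lemma 4.** *Suppose that*

$$\Big\|\sum_{u\in\{0,1\}^l}H_{[u]}^2\Big\|\le\Lambda^2\qquad(0\le l\le b). \tag{D.1}$$

*If the terms are sorted lexicographically by label, every product formula of weight $A$ satisfies $\|S_k\|\le(5bA\Lambda)^k$ for all $k\ge1$.*

*Proof.* For a finite family of matrices $X=(X_u)$, define the norm

$$\nu(X)=\max\Big\{\Big\|\sum_uX_u^\dagger X_u\Big\|,\ \Big\|\sum_uX_uX_u^\dagger\Big\|\Big\}^{1/2}.$$

It does not increase on passing to a subfamily. Suppose $Y_u=\sum_{v\in I_u}B_vC_v$, where the index sets $I_u$ are disjoint. Then

$$\nu(Y)\le\nu(B)\,\nu(C). \tag{D.2}$$

To see this, view $Y_u$ as a block row times a block column. This gives $\|Y_u\psi\|^2\le\nu(B)^2\sum_{v\in I_u}\|C_v\psi\|^2$. Sum over $u$, and repeat the argument for the adjoints.

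Fix a complex $z$ with $x=|z|\Lambda\le1/(5b)$. Let $I+D_u$ be the ordered product of $e^{zH_j}$ over the terms with prefix $u$, an empty product being $I$. For $|u|<b$,

$$D_u=D_{u0}+D_{u1}+D_{u0}D_{u1}.$$

For $|v|=b$, the matrix $H_{[v]}$ is a single term or zero. Hence

$$D_v=zH_{[v]}+(zH_{[v]})\,C_v,\qquad C_v=zH_{[v]}\sum_{k\ge0}\frac{(zH_{[v]})^k}{(k+2)!}.$$

The series is a function of $H_{[v]}$ with norm at most $e-2<1$, so $\nu(C)\le x$.

Unroll the recursion at a word $u$ of length $l$. With each sum over $v$ restricted to words having prefix $u$, we obtain

$$D_u=zH_{[u]}+\sum_{|v|=b}(zH_{[v]})C_v+\sum_{i=l}^{b-1}\ \sum_{|v|=i}D_{v0}D_{v1}.$$

Let $\nu_l=\nu\big((D_u)_{|u|=l}\big)$. By (D.1) and (D.2),

$$\nu_l\le x+x^2+\sum_{i=l+1}^b\nu_i^2.$$

Since $(4b+1)x\le1$, downward induction from $l=b$ gives $\nu_l\le2x$ for every $l$. At $l=0$ this says

$$\|U(z)-I\|\le2|z|\Lambda.$$

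The same bound holds for the backward pass. On the circle $|z|=1/(5bA\Lambda)$ it applies to every pass of $S$, so

$$\|S(z)-I\|\le\prod_{u=1}^s(1+2|a_uz|\Lambda)-1\le e^{2/5}-1<1.$$

Cauchy's estimate completes the proof. ∎

**Proof of Theorem 4.** We choose Pauli strings $Q_1,\dots,Q_b$. The $i$-th label bit of $P_j$ is one if $P_j$ anticommutes with $Q_i$, and zero otherwise.

A uniformly random string gives different bits to two distinct strings with probability $1/2$. So some string separates at least half of the pairs not yet separated. We find one by the method of conditional expectations, fixing one qubit at a time. For each pair, the conditional probability is $1/2$ if the pair differs on an unfixed qubit, and is otherwise already determined. After

$$b\le\Big\lfloor\log_2\binom L2\Big\rfloor+1\le2\log_2L$$

rounds, all labels are distinct.

To verify (D.1), let $\xi\in\{0,1\}^l$ and $Q^\xi=Q_1^{\xi_1}\cdots Q_l^{\xi_l}$. Then

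$$Q^\xi H(Q^\xi)^\dagger=\sum_{u\in\{0,1\}^l}(-1)^{\xi\cdot u}H_{[u]}.$$

Square both sides and average over $\xi$. The cross terms vanish, leaving

$$\sum_uH_{[u]}^2=2^{-l}\sum_\xi Q^\xi H^2(Q^\xi)^\dagger\preceq\Lambda^2I.$$

Lemma 4 now gives the coefficient bound. In particular, this fixed order has scale $R=10\Lambda\log_2L$. Parts (a) and (b) follow from Lemma 3 with (B.2) and (B.3), since each rotation costs $O(\kappa)$ gates. The order is deterministic, so all errors are in operator norm. ∎

## E Proofs of Theorems 5 and 6

In both proofs, $H$ is the Hermitian dilation of $M$. Thus $\|H\|=\|M\|$ and $(\langle0|\otimes I)H(|1\rangle\otimes I)=M$. Given a block-encoding of $H/(2\Lambda)$, precede it by an $X$ gate on the dilation qubit and regard that qubit as an ancilla. This block-encodes $M/(2\Lambda)$ with no larger error.

**Proof of Theorem 5.** Let $H_j$ be the dilation of $c_jV_j$. Then $H_j^2=c_j^2I$, so (2.1) holds. Also

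$$H_j=c_j\,\Gamma_j(X\otimes I)\Gamma_j^\dagger,\qquad \Gamma_j=|0\rangle\langle0|\otimes V_j+|1\rangle\langle1|\otimes I.$$

A rotation therefore needs one controlled $V_j$, its inverse, and one two-qubit gate. Apply Theorem 2(b). ∎

**Proof of Theorem 6.** For each nonzero entry $M_{xy}$, take as a term the dilation of $M_{xy}|x\rangle\langle y|$. Label it by the concatenation $xy\in\{0,1\}^{2n}$. This term acts on only two basis states, so its rotation costs $O(n)$ gates, using $O(n)$ work qubits.

For any prefix length, the groups of terms are the cells $\mathcal I\times\mathcal J$ of a grid partition of the matrix. Let $\Pi_{\mathcal I}$ and $\Pi_{\mathcal J}$ be the coordinate projections. The sum of one group is the dilation of $\Pi_{\mathcal I}M\Pi_{\mathcal J}$. Therefore

$$\sum_uH_{[u]}^2=\Big(\sum_{\mathcal I}\Pi_{\mathcal I}MM^\dagger\Pi_{\mathcal I}\Big)\oplus\Big(\sum_{\mathcal J}\Pi_{\mathcal J}M^\dagger M\Pi_{\mathcal J}\Big)\preceq\Lambda^2I.$$

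By Lemma 4, row-major order has scale $10n\Lambda$. Lemma 3 and (B.3) then give the block-encoding with $n^2L\operatorname{polylog}(n/\epsilon)$ gates.

If $M$ is unitary, then $H^2=I$, and

$$e^{-i\pi H/2}(|1\rangle\otimes\psi)=-i\,|0\rangle\otimes M\psi.$$

Apply the simulation of Appendix B with $\Lambda=1$, $t=\pi/2$ and $R=10n$, and correct the global phase. By (B.2), this also takes $n^2L\operatorname{polylog}(n/\epsilon)$ gates. ∎
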